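# The stable Lagrangian self-shrinkers in ℂ²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lagrangian analogue, for surfaces, of the Colding–Minicozzi classification of stable self-shrinkers. A properly embedded Lagrangian self-shrinker in $\mathbb C^2$ is Lagrangian $F$-stable if and only if it is a plane, the round cylinder, or the Lee–Wang Möbius band. The same holds for proper immersions of every surface except possibly the Klein bottle. The main step is to classify all properly immersed Lagrangian self-shrinking annuli and Möbius bands. No symmetry, curvature bound or asymptotic behaviour is assumed.

## 1. Introduction

In this paper a *shrinker* is a smooth proper Lagrangian immersion $x=(z_1,z_2):L\to\mathbb C^2$ of a connected surface without boundary such that
$$H=-\tfrac12x^\perp .$$
Shrinkers have quadratic area growth, and properness is equivalent to completeness together with polynomial area growth [DX, CZ]. We identify shrinkers that differ by a reparametrization and a unitary map. The basic examples are
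$$\mathcal P=\mathbb R^2,\qquad \mathcal C=S^1(\sqrt2)\times\mathbb R,\qquad \mathcal M=\{(e^{2i\theta}\cosh s,\ \sqrt2\,e^{-i\theta}\sinh s)\}.$$
The last is an embedded Möbius band, with $(\theta,s)\sim(\theta+\pi,-s)$, found by Lee and Wang [LW].

The *entropy* of an immersed surface is $\operatorname{Ent}(x)=\sup_{y\in\mathbb C^2,\,\tau>0}F_{y,\tau}(x)$, where
$$F_{y,\tau}(x)=\frac1{4\pi\tau}\int_L e^{-|x-y|^2/4\tau}\,dA .$$
Put $f=|x|^2/4$ and $d\mu=e^{-f}dA$, and let $d^*$ be the adjoint of $d$ in $L^2(\mu)$. Lagrangian variations are the normal fields $i\alpha^\sharp$ with $\alpha$ a closed 1-form. On a shrinker, the second variation of $4\pi F_{0,1}$ in such a direction is [LZ]
$$Q(\alpha)=\int_L\big(|d^*\alpha|^2-|\alpha|^2\big)\,d\mu .$$
Dilations correspond to $d\theta$, where $\theta$ is the Lagrangian angle. Translations correspond to the forms $d\langle v,x\rangle$.

Following [LZ, LL], a shrinker is *Lagrangian $F$-stable*, or simply *stable*, if $Q(\alpha)\ge0$ for all closed $\alpha$ orthogonal in $L^2(\mu)$ to these forms. We use the natural domain of $Q$, namely the smooth closed forms with $\alpha,d^*\alpha\in L^2(\mu)$.

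### Previous results

Colding and Minicozzi [CM] proved that generalized cylinders are the only entropy-stable embedded shrinking hypersurfaces. Their proof reduces to the mean convex case, which has no counterpart in higher codimension.

Li and Zhang [LZ] proved that closed Lagrangian shrinkers with $b_1\ge2$ are unstable. Chen and Ma [ChM] used this to perturb away compact type I singularities of bounded area for Lagrangian tori. The noncompact case was left open. Li and Zhang asked whether there are stable noncompact examples other than planes and round cylinders. The Möbius band $\mathcal M$ was recently shown to be one [Mö], and the stability of Lee–Wang examples is studied further in [St].

To my knowledge, earlier classifications of noncompact Lagrangian shrinkers assume a symmetry or a pointwise condition, such as Hamiltonian stationarity [CL] or a condition on the curvature.

### New results

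**Theorem A.** *Let $L$ be a shrinker that is not a Klein bottle. Then $L$ is stable if and only if it is $\mathcal P$, $\mathcal C$ or $\mathcal M$.*

The new part is "only if". The theorem covers all noncompact shrinkers. It also covers all embedded ones, since the Klein bottle has no Lagrangian embedding in $\mathbb C^2$ [Sh, N]. I do not know whether an immersed shrinking Klein bottle can be stable.

Blow-ups at type I singularities have bounded second fundamental form. For such shrinkers we obtain the nonlinear statement.

**Theorem B.** *Let $L$ be a shrinker with bounded second fundamental form that is not $\mathcal P$, $\mathcal C$, $\mathcal M$ or a Klein bottle. Then there are Lagrangian immersions $x_\varepsilon$ of $L$, with $x_\varepsilon-x\to0$ uniformly with all derivatives as $\varepsilon\to 0$, such that $\operatorname{Ent}(x_\varepsilon)<\operatorname{Ent}(x)$.*

The perturbation need not have compact support. Both theorems rest on the following result, which does not involve stability.

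**Theorem C.** *Let $L$ be a shrinker homeomorphic to an annulus or a Möbius band. Then one of the following holds.*

1. *$L=\gamma\times\mathbb R$ for a closed shrinking curve $\gamma$ in $\mathbb C$.*
2. *$L$ is the quotient, by a map $(\theta,s)\mapsto(\theta+T_0,\pm s)$, of*
$$x(\theta,s)=(w_1(\theta)\cosh s,\ w_2(\theta)\sinh s),\qquad w_j=\sqrt{2u_j}\,e^{i\varphi_j},$$
*where $u_j>0$, $\Psi:=\theta-\varphi_1-\varphi_2\in(0,\pi)$, and*
$$u_1'=-u_2'=2\cot\Psi,\qquad \varphi_1'=1/u_1,\qquad\varphi_2'=-1/u_2. \tag{1}$$

*If $L$ is embedded, then it is $\mathcal C$ or $\mathcal M$.*

The surfaces in case 2 were constructed from an ansatz by Joyce, Lee and Tsui [JLT]. Most of them have no continuous symmetry. The last assertion is a Lagrangian counterpart, for these topologies, of Brendle's genus zero theorem [B].

To prove Theorem C, we show that $\theta$ and its weighted conjugate function are global coordinates (§3). In these coordinates $f$ solves a scalar elliptic equation on a strip and blows up at the boundary. Moving planes in the strip produce a reflection symmetry of $L$ (§4). A conservation law then forces the level curves of $\theta$ to be lines or hyperbolas (§5). The embedded examples are identified in §6, and Theorems A and B are proved in §§7–8.

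## 2. Preliminaries

Write $(v,w)=\sum v_j\bar w_j$ and $\langle v,w\rangle=\operatorname{Re}(v,w)$. For an oriented orthonormal tangent frame, $e^{i\theta}=\det(e_1,e_2)$ and $H=i\nabla\theta$. The form $d\theta$ is defined even if $L$ is not orientable.

Put $k=|H|=|\nabla\theta|$ and $\mathcal L=\Delta-\langle\nabla f,\nabla\cdot\rangle=-d^*d$. The shrinker equation gives
$$d\theta=\tfrac12\langle ix,dx\rangle,\quad |\nabla f|^2+k^2=f,\quad \Delta f=1-k^2,\quad \mathcal Lf=1-f,\quad \mathcal Lx=-\tfrac12x. \tag{2}$$
The first and last identities imply $d^*d\theta=0$. Shrinkers are real analytic. Since the metric is complete, $\mathcal L$ is essentially self-adjoint on $C_c^\infty\subset L^2(\mu)$.

For $u\in C_c^\infty$,
$$\int(f-1)u^2d\mu=2\int u\langle\nabla u,\nabla f\rangle d\mu\le\tfrac12\int fu^2d\mu+2\int|\nabla u|^2d\mu .$$
As $f$ is proper, $W^{1,2}(\mu)$ embeds compactly in $L^2(\mu)$. Thus $-\mathcal L$ has discrete spectrum $0=\nu_0<\nu_1\le\cdots$, with orthonormal eigenfunctions $\phi_n$.

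Call a 1-form $h\in L^2(\mu)$ *harmonic* if $dh=d^*h=0$. Such a form is orthogonal to every exact form $du\in L^2(\mu)$. For bounded $u$ this follows by cutting off, since $\mu$ is finite, and the general case follows by truncating $u$. Hence harmonic forms inject into $H^1(L;\mathbb R)$. Conversely, projecting a closed $L^2$ form onto $(dC_c^\infty)^\perp$ gives a harmonic form in the same class.

If $\alpha$ is in the domain of $Q$, solving $-\mathcal Lu=d^*\alpha$ gives $\alpha=h+du$, with $h$ harmonic and $u=\sum c_n\phi_n$ in the domain of $\mathcal L$. Then
$$Q(\alpha)=-\|h\|^2+\sum c_n^2\,\nu_n(\nu_n-1).$$
So, as in [LZ] for closed shrinkers, $L$ is stable if and only if both of the following hold:

- **(S1)** every harmonic form is a multiple of $d\theta$;
- **(S2)** every eigenfunction with eigenvalue in $(0,1)$ is a linear function $\langle v,x\rangle$.

**Lemma 1.** *If $d\theta$ is exact, then $L=\mathcal P$.*

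*Proof.* The form $d\theta$ is harmonic, so it vanishes. Thus $x^\perp=0$ and $\nabla^2f=g/2$. The flow of $-\nabla f=-x/2$ contracts $L$ to the unique critical point of $f$ and acts on $x$ by dilation. Hence $x(L)$ lies in the tangent plane at that point. A proper local diffeomorphism onto a plane is a diffeomorphism. ∎

## 3. Global coordinates on an annulus

In §§3–5, $L$ is an oriented annulus unless stated otherwise. By Lemma 1, $d\theta$ has a period $T>0$, and $T\in2\pi\mathbb Z$. We regard $\theta$ as a map to $\mathbb R/T\mathbb Z$. It induces an isomorphism of fundamental groups.

**Proposition 2.** *There are a function $\sigma$ with $d\sigma=e^{-f}{*d\theta}$ and a number $\sigma_0\in(0,\infty)$ such that*
$$(\theta,\sigma):L\to(\mathbb R/T\mathbb Z)\times(-\sigma_0,\sigma_0)$$
*is a diffeomorphism. In particular $k>0$ and $f>0$ everywhere.*

*Proof.* The form $e^{-f}{*d\theta}$ is closed because $d^*d\theta=0$. By the coarea formula,
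$$\int_0^\infty e^{-r/2}\int_{\{f=r\}}k\,ds\,dr\le\int_L fe^{-f/2}dA<\infty.$$
Choose regular values $r_n\to\infty$ with $\ell_n:=\int_{\{f=r_n\}}k\,ds=o(e^{r_n/2})$.

Take the component of $\{f\le r_n\}$ containing a fixed essential circle, and add the relatively compact components of its complement. This gives an exhaustion of $L$ by compact annuli $L_n$ with essential boundary circles $\gamma_n^\pm\subset\{f=r_n\}$.

The integral of $|e^{-f}{*d\theta}|$ over $\gamma_n^\pm$ is at most $e^{-r_n}\ell_n\to0$. So the period of this form vanishes, and $\sigma$ exists. On $\gamma_n^\pm$ it differs from a constant $\sigma_n^\pm$ by at most $e^{-r_n}\ell_n$. With the ends suitably labelled, Stokes' theorem gives
$$\int_{L_n}k^2d\mu=\int_{L_n}d\theta\wedge d\sigma=T(\sigma_n^+-\sigma_n^-)+O(e^{-r_n}\ell_n^2).$$
Hence $\sigma_n^+-\sigma_n^-\to2\sigma_0:=T^{-1}\int_Lk^2d\mu\in(0,\infty)$.

Since $\operatorname{div}(e^f\nabla\sigma)=0$, the maximum principle applies to $\sigma$. Comparing with the value at a fixed point shows that the $\sigma_n^\pm$ are bounded. After passing to a subsequence and adding a constant, $\sigma_n^\pm\to\pm\sigma_0$. The maximum principle between successive circles shows that $\sigma\to\pm\sigma_0$ uniformly at the two ends. The strong maximum principle gives $|\sigma|<\sigma_0$. Thus $\sigma:L\to(-\sigma_0,\sigma_0)$ is proper.

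Suppose that $\sigma$ has a critical point. By the local structure of solutions of elliptic equations in two variables, the level set through it is a finite graph whose vertices have even degree, one of degree at least four. By Euler's formula, its complement in the annulus has at least three components. At most two of them contain an end. So one is relatively compact, contradicting the maximum principle.

Therefore $k>0$, and $(\theta,\sigma)$ is a proper local diffeomorphism. It is a covering that induces an isomorphism on $\pi_1$, hence a diffeomorphism. ∎

In these coordinates,
$$g=k^{-2}(d\theta^2+e^{2f}d\sigma^2),\qquad k^2(1+f_\theta^2+e^{-2f}f_\sigma^2)=f. \tag{3}$$
By (2), $\Delta\log f=k^2(1-f)/f^2$. Using (3), this becomes
$$A(f)_{\theta\theta}+B(f)_{\sigma\sigma}+G(f)=0, \tag{4}$$
where
$$A(s)=\int_1^s\frac{e^r}{r}dr,\qquad B(s)=-\int_s^\infty\frac{e^{-r}}rdr,\qquad G(s)=\frac{e^s(s-1)}{s^2}.$$
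By properness, $f\to\infty$ uniformly as $|\sigma|\to\sigma_0$. For $s\ge2$ we have
$$G(s)\ge \frac{e^s}{2s},\qquad 0<G'(s)\le A'(s). \tag{5}$$

**Structure equations.** Let $e_1=\nabla\theta/k$, complete it to an oriented orthonormal frame $e_1,e_2$, and put $f_j=e_j(f)$. The cubic form $C(X,Y,Z)=\langle D_XY,iZ\rangle$ is symmetric and has trace $d\theta$. Define 1-forms
$$\omega=\langle de_1,e_2\rangle,\qquad a=C(e_1,e_2,\cdot),\qquad b=C(e_2,e_2,\cdot).$$
Since $d\theta(e_2)=0$, we have $a=*b$. Moreover,
$$de_1=i(d\theta-b)e_1+(\omega+ia)e_2,\qquad de_2=(-\omega+ia)e_1+ibe_2, \tag{6}$$
$$x/2=(f_1-ik)e_1+f_2e_2. \tag{7}$$
Differentiating (7) and comparing components gives
$$\begin{aligned}
k\,df_1&=\tfrac12d\theta-k^2(d\theta-b)+f_2k\omega, &\qquad dk&=f_1(d\theta-b)+f_2a,\\
k\,df_2&=\tfrac12{*d\theta}-f_1k\omega-k^2a, & k\omega&=f_1a+f_2b .
\end{aligned} \tag{8}$$

## 4. Reflection symmetry

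We apply the method of moving planes (Alexandrov; see [GNN]) to (4). The difficulty is to start the method: the equation degenerates at the boundary, and nothing is known about the rate at which $f$ blows up.

**Lemma 3.** *There is $\lambda\in(0,\sigma_0)$ such that*
$$f(\theta,2\lambda-\sigma)\le f(\theta,\sigma)\quad\text{for all }\theta\text{ and all }\sigma\in[\lambda,\sigma_0). \tag{9}$$

*Proof.* Use the coordinate $t=\sigma_0-\sigma$. Choose $t_0<\sigma_0$ so that $f\ge2$ for $t\le t_0$.

*Step 1: an integral bound.* The function $\beta(t)=\int B(f)\,d\theta$ is negative and tends to $0$ as $t\to0$. By (4), $\beta''=-\int G(f)\,d\theta<0$ on $(0,t_0]$. Hence $\beta'<0$ there, and
$$\iint_{0<t<t_0}G(f)\le-\beta'(t_0)<\infty.$$
Put $I_\delta=\iint_{\delta/2<t<4\delta}G(f)$. The numbers $I_{8^{-n}}$ are summable. So there is a sequence $\delta\to0$ along which
$$I_\delta\log(1/\delta)\to0. \tag{10}$$

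*Step 2: a pointwise bound for most $\theta$.* Fix $\varepsilon>0$ with $\varepsilon^2<1/(2T)$. Put $\kappa=\log(\varepsilon/\delta)$, which is at least $2$ for small $\delta$. Call $\theta$ *good* if $f(\theta,t)\le\kappa+1$ for all $t\in[\delta,2\delta]$, and *bad* otherwise. We claim that the measure of the bad set tends to zero along the sequence (10).

Let $\phi(s)=\min\{(s-\kappa)^+,1\}$ and $\Phi(s)=\int_\kappa^s\phi B'$. Choose a cutoff $0\le\zeta(t)\le1$ supported in $(\delta/2,4\delta)$, equal to $1$ on $[\delta,2\delta]$, with $|\zeta''|\le C\delta^{-2}$. Multiplying (4) by $\zeta\phi(f)$ and integrating by parts gives
$$\iint\zeta\phi'(f)\big(A'(f)f_\theta^2+B'(f)f_t^2\big)=\iint\zeta\phi(f)G(f)+\iint\zeta''\Phi(f).$$
The function $\Phi(f)$ vanishes where $f\le\kappa$. Elsewhere, by (5),
$$0\le\Phi(f)\le e^{-\kappa}/\kappa\le2e^{-2\kappa}G(f).$$
Since $\delta^{-2}e^{-2\kappa}=\varepsilon^{-2}$, the right side of the identity is at most $C_\varepsilon I_\delta$.

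On $\{\kappa<f<\kappa+1\}$ we have $B'(f)\ge e^{-\kappa-1}/(\kappa+1)$. On $\{f>\kappa\}$ we have $1\le2\kappa e^{-\kappa}G(f)$. Therefore
$$\iint_{\delta<t<2\delta}\Big(\delta\,|\partial_t\phi(f)|^2+\delta^{-1}\phi(f)^2\Big)\le C_\varepsilon\kappa I_\delta .$$
The one-dimensional Sobolev inequality in $t$ now gives
$$\int\max_{\delta\le t\le2\delta}\phi(f)^2\,d\theta\le C_\varepsilon\kappa I_\delta\to0.$$
This proves the claim. Fix a small $\delta$ for which the bad set has measure at most $1$.

*Step 3: comparison.* For $0<t\le\delta$ put
$$f^*(\theta,t)=f(\theta,2\delta-t),\qquad U=A(f^*)-A(f),\qquad V=B(f^*)-B(f).$$
The functions $U$ and $V$ have the same sign. They are negative near $t=0$ and vanish at $t=\delta$. Where they are positive, (4) and (5) give
$$U_{\theta\theta}+V_{tt}+U\ge0.$$
Let $\psi=\sin(\pi t/\delta)$, and set
$$W(\theta)=\int_0^\delta U^+\psi\,dt,\qquad Z(\theta)=\int_0^\delta V^+\psi\,dt.$$
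Kato's inequality gives $(U^+)_{\theta\theta}\ge1_{\{U>0\}}U_{\theta\theta}$. Integration by parts on each $t$-interval where $V>0$ gives $\int1_{\{V>0\}}V_{tt}\psi\,dt\le\int V^+\psi''dt$. Hence, in the sense of distributions,
$$W''+W\ge(\pi/\delta)^2Z.$$
Since $B'(s)/A'(s)=e^{-2s}$, for good $\theta$ we have $V^+\ge e^{-2\kappa-2}U^+$. As $\pi>e$, it follows that
$$W''+W\ge\varepsilon^{-2}1_{\rm good}\,W. \tag{11}$$

Suppose $W\not\equiv0$, and normalize so that $\max W=W(\theta_0)=1$. Then $W''\ge-1$, so $W\ge1-(\theta-\theta_0)^2/2$. Thus $W\ge1/2$ on an interval of length $2$, whose good part has measure at least $1$. Integrating (11) over the circle gives $T\ge\varepsilon^{-2}/2$, contrary to the choice of $\varepsilon$.

So $W\equiv0$. This is (9) with $\lambda=\sigma_0-\delta$. ∎

**Proposition 4.** *We have $f_\sigma>0$ for $\sigma>0$. After applying an element of $SU(2)$,*
$$x(\theta,-\sigma)=Dx(\theta,\sigma),\qquad D=\operatorname{diag}(1,-1).$$

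*Proof.* The set of $\lambda\in(0,\sigma_0)$ satisfying (9) is relatively closed, and it is nonempty by Lemma 3.

For $\lambda$ in this set, $f(\theta,\sigma)-f(\theta,2\lambda-\sigma)$ is a nonnegative solution of a linear elliptic equation with smooth coefficients on $\{\lambda\le\sigma<\sigma_0\}$. It tends to $+\infty$ as $\sigma\to\sigma_0$, because $2\lambda-\sigma_0>-\sigma_0$. By the strong maximum principle it is positive for $\sigma>\lambda$. By Hopf's lemma, $f_\sigma(\cdot,\lambda)>0$.

Inequality (9) then persists for nearby $\lambda$. It holds near $\sigma=\lambda$ because $f_\sigma>0$, near $\sigma_0$ because $f\to\infty$, and in between by compactness. So (9) holds, and $f_\sigma(\cdot,\lambda)>0$, for every $\lambda\in(0,\sigma_0)$.

Letting $\lambda\to0$ gives $f(\theta,-\sigma)\le f(\theta,\sigma)$ for $\sigma>0$. The same argument from the other end gives the opposite inequality.

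Thus $\iota(\theta,\sigma)=(\theta,-\sigma)$ preserves $f$, and by (3) it preserves $k$ and $g$. Pullback by $\iota$ fixes $d\theta$ and $f_1$, and reverses the signs of $f_2$ and $\omega$. By the first equation of (8) it fixes $b$, so it reverses $a=*b$.

The unitary frames $(e_1\circ\iota,-e_2\circ\iota)$ and $(e_1,e_2)$ therefore satisfy the same system (6). They differ by a constant $D\in U(2)$, and (7) gives $x\circ\iota=Dx$. On $\{\sigma=0\}$ we have $De_1=e_1$ and $De_2=-e_2$. So $D$ is conjugate under $SU(2)$ to $\operatorname{diag}(1,-1)$. ∎

## 5. A conservation law and the explicit form of $L$

Define real functions $m,p,q$ by
$$(De_1,e_1)=m=-(De_2,e_2),\qquad (De_1,e_2)=p+iq.$$
Put
$$J=kf_2=k^2e^{-f}f_\sigma,\qquad E=\tfrac12e^{-f}k\operatorname{Im}(Dx,e_2)=e^{-f}(kf_1q-k^2p).$$

**Lemma 5.** $\ *dE=e^{-f}(q\,dJ-J\,dq)$.

*Proof.* From (6),
$$dp=-2m\omega-q(d\theta-2b),\qquad dq=-2ma+p(d\theta-2b).$$
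With $\Lambda=f_2^2-f_1^2-k^2$, equations (8) give
$$\begin{aligned}
dJ&=\tfrac12{*d\theta}+\Lambda a+f_1f_2(d\theta-2b),\\
d(kf_1)&=\tfrac12d\theta+(f_1^2-k^2)(d\theta-b)+2f_1f_2a+f_2^2b.
\end{aligned}$$
Collecting the coefficients of $m$, $p$ and $q$,
$$d(kf_1q-k^2p)=2mJb-p(kf_1d\theta+2Ja)+q\big[(\tfrac12+f_1^2)d\theta+\Lambda b+2f_1f_2a\big].$$
Also,
$$(kf_1q-k^2p)\,df=(f_1q-kp)(f_1d\theta+f_2{*d\theta}).$$
Subtracting,
$$e^fdE=2mJb+pJ({*d\theta}-2a)+q\big[\tfrac12d\theta+\Lambda b-f_1f_2({*d\theta}-2a)\big].$$
Apply $*$, using $*b=a$ and $*({*d\theta}-2a)=-(d\theta-2b)$. The result is $-J\,dq+q\,dJ$. ∎

By Proposition 4, $J>0$ on $\{\sigma>0\}$. There Lemma 5 reads $e^fJ^{-2}{*dE}=-d(q/J)$, so
$$\operatorname{div}\big(e^fJ^{-2}\nabla E\big)=0 .$$
On $\{\sigma=0\}$ we have $Dx=x$, so $E=0$ by (7). At the end $\sigma\to\sigma_0$ we have $|E|\le fe^{-f}\to0$. If $E$ were not identically zero on $\{\sigma>0\}$, it would have a nonzero interior extremum, contrary to the strong maximum principle. So $E=0$ there, and on all of $L$ by analyticity.

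**Proof of the dichotomy in Theorem C.** We now have $\operatorname{Im}(Dx,x_\sigma)=0$, and (7) gives $\operatorname{Im}(x,x_\sigma)=0$. Hence
$$\operatorname{Im}(\bar z_j\,\partial_\sigma z_j)=0,\qquad j=1,2.$$
By analyticity, each $z_j(\theta,\cdot)$ takes its values in a real line through $0$.

On $\{\sigma=0\}$ we have $z_2=0$, $z_1\ne0$ and $\partial_\sigma z_2\neq0$. Lift $\theta$ to $\mathbb R$, and let $\varphi_1(\theta)$ and $\varphi_2(\theta)$ be smooth arguments of $z_1(\theta,0)$ and $\partial_\sigma z_2(\theta,0)$. Then $z_j=r_je^{i\varphi_j(\theta)}$ with $r_j$ real.

Since $x_\theta=e_1/k$, $x_\sigma=e^fe_2/k$, and $(e_1,e_2)$ is unitary with determinant $e^{i\theta}$,
$$\partial_\theta z_1=e^{i\theta-f}\partial_\sigma\bar z_2,\qquad\partial_\theta z_2=-e^{i\theta-f}\partial_\sigma\bar z_1 .$$
With $\Psi=\theta-\varphi_1-\varphi_2$, these equations become
$$\partial_\theta r_1+i\varphi_1'r_1=e^{i\Psi-f}\partial_\sigma r_2,\qquad \partial_\theta r_2+i\varphi_2'r_2=-e^{i\Psi-f}\partial_\sigma r_1. \tag{12}$$
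The first identity of (2) gives
$$r_1^2\varphi_1'+r_2^2\varphi_2'=2. \tag{13}$$
At $\sigma=0$, (13) gives $\varphi_1'>0$, and then (12) gives $\sin\Psi>0$. So we may take $\Psi\in(0,\pi)$.

Comparing real and imaginary parts in (12) gives
$$\partial_\theta r_j=(\varphi_j'\cot\Psi)\,r_j. \tag{14}$$
The coefficient depends only on $\theta$. Hence $r_j=\rho_j(\theta)X_j(\sigma)$ with $\rho_j>0$. Here $X_1$ is even, $X_2$ is odd, and we normalize $X_1(0)=1$. Separating variables in (13) gives a constant $c$ with
$$\rho_1^2\varphi_1'=2,\qquad\rho_2^2\varphi_2'=-2c,\qquad X_1^2-cX_2^2=1.$$
The curve $(X_1,X_2)$ is a proper immersion of an open interval. So $c\ge0$, and the curve parametrizes the component of this conic through $(1,0)$. Put $w_j=\rho_je^{i\varphi_j}$.

If $c=0$, then $X_1=1$ and $w_2$ is constant. This is case 1.

If $c>0$, rescale $X_2$ and $\rho_2$ so that $c=1$, and write $(X_1,X_2)=(\cosh s,\sinh s)$. With $u_j=\rho_j^2/2$, equation (14) gives (1). This is case 2 with $T_0=T$.

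Finally, let $L$ be a Möbius band, and apply the above to its orientation cover. The deck involution preserves $x$ and $d\theta$, reverses $d\sigma$, and has no fixed point. It is therefore $(\theta,\sigma)\mapsto(\theta+T_0,-\sigma)$ with $T_0=T/2$. Hence $w_1(\theta+T_0)=w_1(\theta)$ and $w_2(\theta+T_0)=-w_2(\theta)$. This excludes $c=0$ and gives case 2. ∎

## 6. The core curve

In both cases of Theorem C, the *core* $w_1:\mathbb R/T_0\mathbb Z\to\mathbb C\setminus\{0\}$ has strictly increasing argument. (In case 1 we put $T_0=T$.) Let $N\ge1$ be its winding number. The core is simple exactly when $N=1$, which holds if $L$ is embedded. So the next proposition completes the proof of Theorem C.

**Proposition 6.** *If $N=1$, then $L$ is $\mathcal C$ or $\mathcal M$.*

*Proof.* In case 1, use the theorem of Abresch and Langer [AL] that the only simple closed shrinking curve is the circle of radius $\sqrt2$.

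In case 2, over one period $T_0$ the angle $\varphi_1$ increases by $2\pi$, and $\varphi_2$ decreases by $n\pi$ for some integer $n\ge1$. The function $\Psi$ is periodic, because $\cot\Psi=u_1'/2$. Thus $0<T_0=2\pi-n\pi$. So $n=1$, $T_0=\pi$, and $L$ is a Möbius band.

Write $u=u_1$ and $u_2=S-u$, with $S$ constant. By (1), $\Psi'=1-1/u+1/(S-u)$. It follows that
$$\Pi(u)\sin^2\Psi=c_0,\qquad\text{where }\ \Pi(u)=u(S-u)e^{-u},$$
for a constant $c_0>0$. Hence $(u')^2=4(\Pi(u)/c_0-1)$.

Suppose $u$ is not constant. Since $\log\Pi$ is strictly concave, $u$ oscillates monotonically between the two simple roots $u_-<u_+$ of $\Pi=c_0$. Let $l\ge1$ be the number of full oscillations along the core. We show that $l\ge2$ and that $l<2$.

By (1), the core has tangent angle $\theta-\varphi_2$ and speed $\big(2(S-u)e^{-u}/c_0\big)^{1/2}$. Its curvature is therefore
$$\Big(1+\frac1{S-u}\Big)\Big(\frac{c_0e^u}{2(S-u)}\Big)^{1/2},$$
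which is strictly increasing in $u$. The core is simple, so the four-vertex theorem gives $l\ge2$.

On the other hand, $\Pi(u)/u=(S-u)e^{-u}$ is strictly convex on $(0,S)$ and equals $c_0/u_\pm$ at $u_\pm$. Comparing it with its chord gives
$$\frac{\Pi(u)}{c_0}-1<\frac{(u-u_-)(u_+-u)}{u_-u_+}\qquad\text{for }u_-<u<u_+.$$
So in one oscillation $\varphi_1$ increases by
$$\int_{u_-}^{u_+}\frac{du}{u\sqrt{\Pi(u)/c_0-1}}>\int_{u_-}^{u_+}\frac{\sqrt{u_-u_+}\,du}{u\sqrt{(u-u_-)(u_+-u)}}=\pi .$$
Hence $2\pi>l\pi$, a contradiction.

Thus $u$ is constant. The total changes of $\varphi_1$ and $\varphi_2$ give $u_1=1/2$ and $u_2=1$. Up to a diagonal unitary map, $L=\mathcal M$. ∎

## 7. Proof of Theorem A

To use (S1) on a noncompact surface, we must represent cohomology classes by $L^2$ forms. This amounts to ruling out very thin necks far from the origin.

**Lemma 7.** *If $b_1(L)\ge2$, then two independent classes in $H^1(L;\mathbb R)$ are represented by closed forms, locally differentials of Lipschitz functions, with $|\alpha|\le C(1+|x|)$. If the second fundamental form is bounded, these forms can be chosen smooth and bounded with all their derivatives.*

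*Proof.* This is clear if $L$ is compact. If $L$ contains a one-holed torus, take compactly supported Poincaré duals of two curves in it that cross once.

Otherwise $L$ has finite genus. By the classification of surfaces [R], $L=\bar L\setminus K$ with $\bar L$ closed and $K$ compact and totally disconnected. Cover $K$ by the interiors of finitely many disjoint closed discs, each meeting $K$. Choose them to avoid $\{f\le2\}$ and two loops that are independent in $H_1(L;\mathbb R)$.

Remove from $\bar L$ one point of $K$ in each disc. The resulting surface contains $L$ and deformation retracts onto the complement of the open discs. So it carries two cohomology classes that are independent on the two loops. In each disc, these classes are multiples of the winding number about the removed point.

Let $Y$ be the intersection of one of the discs with $L$. It suffices to represent the winding number on $Y$ by a form with the stated bound. We can then patch with an exact form in a collar of $\partial Y$.

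*Claim. There is $c>0$ such that $\int_\gamma\sqrt f\,ds\ge c$ for every simple loop $\gamma\subset Y$ with nonzero winding number.*

Suppose $\eta:=\int_\gamma\sqrt f\,ds\le1/4$. Pick $x_0\in x(\gamma)$ and let $R=|x_0|\ge2\sqrt2$. The loop has length less than $1$, so $|x|\ge R/2$ along it. Its length is therefore at most $1/R$.

The loop bounds a connected noncompact region $\Omega\subset Y$. By properness, $x(\Omega)$ contains a point $y$ with $|y-x_0|=3/R$. The ball $B_{1/R}(y)$ misses $x(\gamma)$, and $|H|\le R$ in it. By the monotonicity formula for surfaces with bounded mean curvature, $\Omega$ has area at least $c_1R^{-2}$ in this ball.

On $B_{4/R}(x_0)$ we have $|f-R^2/4|\le3$ and $f\ge R^2/16$. On $\Omega$ we have $f-1\ge f/2$. Integrating $\mathcal Lf=1-f$ over $\Omega$ gives
$$c_2e^{-R^2/4}\le\int_\Omega(f-1)\,d\mu\le\int_\gamma e^{-f}|\nabla f|\,ds\le e^3e^{-R^2/4}\eta,$$
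with $c_2>0$ universal. This proves the claim.

A generic loop splits into simple loops, each of winding number $0$ or $\pm1$. So every loop in $Y$ of winding number $n$ has length at least $c|n|$ in the metric $fg$. Consider the corresponding infinite cyclic cover of $Y$, with deck generator $\tau$, base point $o$, and distance $\tilde d$ induced by $fg$. Define
$$v(P)=\inf_{n\in\mathbb Z}\big(n+c^{-1}\tilde d(P,\tau^no)\big).$$
This is finite because $\tilde d(o,\tau^no)\ge c|n|$. It is Lipschitz and satisfies $v\circ\tau=v+1$. Hence $dv$ descends to $Y$, represents the winding number, and satisfies $|dv|\le\sqrt f/c$.

Now suppose the second fundamental form is bounded. Then so are all its derivatives, by the interior estimates for the mean curvature flow $\sqrt{-t}\,L$. The injectivity radius is also positive. The loops in the claim bound no disc in $L$, so their $g$-lengths have a positive lower bound. The same construction with $g$ in place of $fg$ gives bounded forms. Mollifying their local primitives at a fixed small scale in normal coordinates gives smooth forms in the same classes with all derivatives bounded. ∎

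**Lemma 8.** *If $L$ is an annulus or a Möbius band with $N\ge2$, then $\nu_1<1/2$.*

*Proof.* The eigenfunction $\operatorname{Re}z_1=X_1\rho_1\cos\varphi_1$ has eigenvalue $1/2$. Since $X_1>0$, it has $2N\ge4$ nodal domains. Some nonzero combination of its restrictions to two of them has mean zero and Rayleigh quotient $1/2$. If $\nu_1=1/2$, this combination would be an eigenfunction vanishing on an open set, which is impossible. ∎

**Necessity.** Let $L$ be stable and not a Klein bottle. If $b_1(L)\ge2$, Lemma 7 gives two independent harmonic forms, contrary to (S1). If $b_1(L)=0$, Lemma 1 gives $L=\mathcal P$.

If $b_1(L)=1$, then $L$ is an annulus or a Möbius band. By (S2) we have $\nu_1=1/2$, so $N=1$ by Lemma 8. Proposition 6 shows that $L$ is $\mathcal C$ or $\mathcal M$.

**Sufficiency.** This is known [LZ, Mö], but the proof is short. Condition (S1) holds for all three surfaces, because $[d\theta]$ spans $H^1$. Condition (S2) for $\mathcal P$ and $\mathcal C$ follows from Fourier series and Hermite polynomials.

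On $\mathcal M$ the metric is $\rho\,(ds^2+2d\theta^2)$, with $\rho=2\cosh^2s+\sinh^2s$. Separate variables as $\phi(s)e^{\pm in\theta}$ with $n\ge0$. Let $\nu(j,n)$ be the eigenvalue for which $\phi$ has $j$ zeros on $\mathbb R$. By Sturm–Liouville theory it is strictly increasing in $j$ and in $n$, and $\phi$ has the parity of $j$. The function descends to $\mathcal M$ exactly when $j\equiv n\pmod 2$.

The eigenfunctions $1$, $z_1$, $z_2$, $f-1$ and $z_1\bar z_2$ show that
$$\nu(0,0)=0,\qquad\nu(0,2)=\nu(1,1)=\tfrac12,\qquad\nu(2,0)=\nu(1,3)=1 .$$
Moreover,
$$-\mathcal L(z_1^2)=z_1^2+2\rho^{-1}(2\cosh^2s-\sinh^2s)\,e^{4i\theta}.$$
Pairing this with the ground state of mode $4$, whose profile $\phi$ is positive, gives $\nu(0,4)>1$. By monotonicity all the remaining eigenvalues exceed $1$. So (S2) holds. ∎

## 8. Proof of Theorem B

We follow the passage from $F$-instability to entropy instability in [CM].

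First suppose that no nonzero linear function vanishes on $L$. Then $d\theta$ and the forms $d\langle v,x\rangle$ span a 5-dimensional space $\mathcal V$.

**A bounded destabilizing variation.** By Theorem A, (S1) or (S2) fails.

If (S1) fails, then $b_1\ge2$. Lemma 7 gives a closed form $\alpha_0$, bounded with all its derivatives, whose harmonic part $\alpha_1=\alpha_0+du$ is not a multiple of $d\theta$.

If (S2) fails, take $\alpha_0=0$ and $\alpha_1=du$, where $u$ is a nonlinear eigenfunction with eigenvalue in $(0,1)$.

In both cases $Q$ is negative definite on $\mathcal V\oplus\mathbb R\alpha_1$. Approximate $u$ by a compactly supported function in the graph norm of $\mathcal L$. This gives a closed form $\alpha$, bounded with all its derivatives, such that $Q$ is negative definite on $\mathcal V\oplus\mathbb R\alpha$.

Pull $\alpha$ back to a neighbourhood of uniform width of the zero section in the normal bundle. Flow by its dual vector field with respect to the symplectic form pulled back from $\mathbb C^2$, as in [ChM, Lemma 2.1]. This gives Lagrangian immersions $x_\varepsilon$ with $x_0=x$ and initial velocity $i\alpha^\sharp$. The difference $x_\varepsilon-x$ is bounded with all its derivatives, both on $L$ and in $\varepsilon$.

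**Centres and scales near $(0,1)$.** Put
$$\Gamma(y,\tau,\varepsilon)=F_{y,\tau}(x_\varepsilon)=F_{0,1}\big(\tau^{-1/2}(x_\varepsilon-y)\big).$$
This function has a critical point at $(0,1,0)$. Its Hessian there is
$$(4\pi)^{-1}Q\big(d\langle i\dot y,x\rangle+\dot\tau\,d\theta+\dot\varepsilon\,\alpha\big),$$
which is negative definite. So there is a small ball $\mathcal B$ about $(0,1)$ such that $\Gamma<\Gamma_0:=\Gamma(0,1,0)$ for $(y,\tau)\in\mathcal B$ and small $\varepsilon$, except at $(0,1,0)$.

**Other centres and scales.** Huisken's monotonicity formula [H], applied to $\sqrt{-t}\,L$, gives
$$F_{y,\tau}(x)\le F_{sy,\,1+s^2(\tau-1)}(x),\qquad0<s\le1.$$
Hence $\operatorname{Ent}(x)=\Gamma_0$. Moreover, there is $c>0$ such that $F_{y,\tau}(x)\le\Gamma_0-c$ outside the concentric ball of half the radius of $\mathcal B$.

For any properly immersed surface with bounded mean curvature and polynomial area growth, the first variation formula gives
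$$\partial_\tau F_{y,\tau}=\frac1{4\pi\tau}\int\Big(\frac{|(x-y)^\perp|^2}{4\tau^2}+\frac{\langle H,x-y\rangle}{2\tau}\Big)e^{-|x-y|^2/4\tau}dA\ \ge-\tfrac14\sup|H|^2\,F_{y,\tau}.$$
So for $\tau\le\tau_0$ we have $F_{y,\tau}(x_\varepsilon)\le e^{C\tau_0}F_{y,\tau_0}(x_\varepsilon)$, with $C$ independent of $\tau_0$, $y$ and small $\varepsilon$.

For $\tau\ge\tau_0$, the bound $\|x_\varepsilon-x\|_{C^1}\le C|\varepsilon|$ gives
$$F_{y,\tau}(x_\varepsilon)\le(1+C_{\tau_0}|\varepsilon|)\,F_{y,(1+|\varepsilon|)\tau}(x).$$
Choose $\tau_0$ small and then $\varepsilon$ small. These estimates give $F_{y,\tau}(x_\varepsilon)\le\Gamma_0-c/2$ outside $\mathcal B$. Together with the estimate on $\mathcal B$, which we may take closed, this gives $\operatorname{Ent}(x_\varepsilon)<\operatorname{Ent}(x)$ for small $\varepsilon\ne0$.

**The product case.** Suppose $\langle v,x\rangle\equiv0$ for some $v\neq0$. Then $iv$ is everywhere tangent, so $L=\gamma\times\mathbb R$ for a properly immersed shrinking curve $\gamma$. Shrinking curves other than lines are bounded [AL], so $\gamma$ is closed. Since $L\ne\mathcal C$, we have $N\ge2$.

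The proof of Lemma 8, applied to $\gamma$, gives an eigenvalue in $(0,1/2)$. The argument above, applied to curves in $\mathbb C$, then gives closed curves $\gamma_\varepsilon$ of smaller entropy. Finally, $\gamma_\varepsilon\times\mathbb R$ is Lagrangian and has the same entropy as $\gamma_\varepsilon$. ∎
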